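\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\HH{\mathbb{H}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\PP{\mathbf{P}}
\def\mm{\mathbf{m}}
\def\nn{\mathbf{n}}
\def\hh{\mathfrak{h}}
\def\ff{\mathcal{F}}
\def\LL{\mathcal{L}}
\def\ve{\varepsilon}
\def\dd{\mathrm{d}}
\def\wt{\widetilde}
\def\re{\operatorname{Re}}
\def\rem{\noindent{\bf Remark. }}

\title{Hearing the perimeter of a quantum disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Dirichlet spectrum of a Liouville quantum gravity disk determines its
boundary length. This holds for every $\gamma\in(0,2)$, and in particular for the Brownian disk.
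Almost surely, the heat trace at time $t$ differs from its Weyl term by $O(t^{-1/2-\delta})$
for every $\delta>0$. After averaging over scales, the difference is $-b_\gamma L\,t^{-1/2}$,
where $L$ is the boundary length and $b_\gamma$ is a positive constant. The proof welds two
disks into a sphere, and counts the Brownian loops that meet the interface by means of the
ergodic theorem.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\lambda_1\leq\lambda_2\leq\cdots$ be the Dirichlet eigenvalues of $-\frac12\Delta$ in a smooth
planar domain with area $A$ and perimeter $L$. By a classical formula \cite{Ple,Kac}, the heat trace
$H(t)=\sum_n e^{-\lambda_nt}$ satisfies
\begin{equation}\label{kac}
H(t)=\frac{A}{2\pi t}-\frac{L}{4\sqrt{2\pi t}}+O(1),\qquad t\to0,
\end{equation}
so that one can hear both the area and the perimeter. The same question makes sense in
Liouville quantum gravity with parameter $\gamma\in(0,2)$, where the Laplacian is replaced by the
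generator of Liouville Brownian motion \cite{Ber1,GRV}. Berestycki and Wong \cite{BW} found the first
term. For the Gaussian free field with zero boundary conditions, they proved that Weyl's law holds in
probability, with $1/(2\pi)$ replaced by
$$c_\gamma:=\frac{2}{\pi(4-\gamma^2)}.$$
They asked about the next term, and whether one can hear the shape of the surface. Berestycki and
Klein \cite{BK} have since related the exponents that govern the next order of the heat trace, and the
heat content, to the KPZ formula. They point to the quantum disk as a case of special interest.
This is the canonical surface with a free boundary \cite{DMS}. It carries a natural boundary length,
and for $\gamma=\sqrt{8/3}$ it is the Brownian disk \cite{MS}. Our purpose is to
establish the analog of the perimeter term of \eqref{kac} for the quantum disk. To our knowledge, no
such term had been identified, and it was not known whether the boundary length is a function of the
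spectrum.

Here is the result (the precise statement is Theorem \ref{main} below). Consider a quantum disk with
boundary length $L$ and area $A$. Almost surely, for every $\delta>0$,
\begin{equation}\label{res1}
H(t)=\frac{c_\gamma A}{t}+O(t^{-1/2-\delta}),\qquad t\to0.
\end{equation}
Moreover, there is a constant $b_\gamma\in(0,\infty)$ such that, in probability,
\begin{equation}\label{res2}
\int_0^1\sqrt t\,\Big(H(t)-\frac{c_\gamma A}{t}\Big)\,\ve t^{\ve-1}\,\dd t
\;\underset{\ve\to0}{\longrightarrow}\;-b_\gamma L.
\end{equation}
The probability measure $\ve t^{\ve-1}\dd t$ averages over about $1/\ve$ dyadic scales. It follows that
the exponent $1/2$ in \eqref{res1} cannot be improved, and that the spectrum determines $A$ and $L$
(Corollary \ref{hear}).

The way in which the boundary length enters is borrowed from Le Gall \cite[Section 5]{LG}. In order to
view the Brownian disk from a boundary point, he recovers the boundary measure from the volume of a
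thin boundary layer. In the half-plane model, scaling turns a thin layer along a fixed segment into a
layer of unit width along a long segment. The ergodic theorem then gives a multiple of the
length, with a constant in $(0,\infty]$, and local absolute continuity carries this over to the disk.
We follow the same three steps, with a layer made of Brownian loops in place of a tubular neighborhood.
The heat trace is indeed encoded by the durations of loops under the Brownian loop measure \cite{LW}.
See \cite{APPS} for a use of this fact on smooth approximations of Liouville surfaces.

The boundary term is, however, a difference of two large quantities, and it accounts for loops that
are {\it missing} from the disk. We make these loops visible by welding the disk to an independent
copy. By a theorem of Ang, Holden and Sun \cite{AHS2}, this produces a sphere decorated by an
SLE loop. The missing loops are now those that meet the SLE, and their mass is a positive additive
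functional of Sheffield's quantum zipper \cite{She}, to which the ergodic theorem applies. This
is also the reason why $b_\gamma$ does not vanish.

It remains to show that the sphere itself contributes no term of order $t^{-1/2}$ to the
average \eqref{res2}. For this we continue the spectral zeta function analytically up to the line
$\re s=1/2$, by expanding it in conditionally centered terms indexed by Euclidean scales
(Proposition \ref{bulk}). The method is in the spirit of Biggins' treatment of complex martingales in
branching random walks \cite{Big}. Related second-order questions for random self-similar fractals are
studied in \cite{CCH}. By analogy with that work, we expect the interior of the disk to produce
centered fluctuations of order exactly $t^{-1/2}$, so that the averaging in \eqref{res2} could not be
removed. We neither prove nor use this, and we leave open whether the spectrum determines the whole
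surface.

Section \ref{sec:prelim} collects what we need about fields and Brownian loops. Section \ref{sec:bulk}
deals with the zeta function away from any free boundary. Section \ref{sec:sle} contains the ergodic
argument, and the two are combined in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

We fix $\gamma\in(0,2)$, and we set $Q:=\frac2\gamma+\frac\gamma2$ and
$\xi(s):=\gamma Qs-\gamma^2s^2/2$ for $s\in\C$. Then
\begin{equation}\label{xi}
\xi(s)-2=\frac{\gamma^2}{2}(s-1)\Big(\frac4{\gamma^2}-s\Big),\qquad
\xi\Big(\frac12+\ve\Big)=1+\frac{\gamma^2}8+2\ve-\frac{\gamma^2\ve^2}{2}.
\end{equation}
We put $p_*:=\min(2,4/\gamma^2)$ and fix $p\in(1,p_*)$. We always write $\sigma=\re s$. The letters $c,C$
denote positive constants that may change from line to line, and $|V|$ is the Lebesgue measure of
$V\subset\C$.

\subsection{Fields and quantum surfaces}

The facts in this subsection can be found in \cite{BP}. We write $\phi_r(z)$ for the average of a field
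$\phi$ on the circle $\partial B(z,r)$. The letter $h$ is reserved for the whole-plane Gaussian free field
(GFF) normalized by $h_1(0)=0$. Its covariance in the unit disk $\D$ is $\log(1/|x-y|)$. For
$B(z,r)\subset\D$, set
$$h^{z,r}:=\big(h(z+r\,\cdot)-h_r(z)\big)\big|_{\D},\qquad M_{z,r}:=r^{\gamma Q}e^{\gamma h_r(z)}.$$
Then $h^{z,r}$ is distributed as $h|_\D$ and is independent of $M_{z,r}$, and $\E[M_{z,r}^s]=r^{\xi(s)}$.

Let $\ff_{z,r}$ be the $\sigma$-field generated by $h$ outside $B(z,r)$. By the Markov property,
$h^{z,r}$ is the sum of a zero-boundary GFF independent of $\ff_{z,r}$ and of a harmonic function that
vanishes at $0$. This {\it harmonic part}, like $M_{z,r}$, is determined by $h$ in any neighborhood of
$\partial B(z,r)$. The zero-boundary fields attached to disjoint balls are independent of each other
and of the field outside these balls.

Let $\mathbf c$ be a standard Gaussian variable independent of $h$. We call a field $\phi$ {\it regular}
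on an open set $O\subset\C$ if, for every open $V\Subset O$, the laws of $\phi|_V$ and $(h+\mathbf c)|_V$
are equivalent. By the Markov property and the Cameron--Martin theorem, $h$ is regular on $\D$, and a
free-boundary GFF is regular away from the boundary and from the curve used to normalize it. Regularity is
preserved by the addition of a deterministic locally Lipschitz function, and by the change of coordinates
\begin{equation}\label{coord}
\phi\mapsto\phi\circ\psi+Q\log|\psi'|
\end{equation}
for a deterministic conformal map $\psi$. Almost sure properties, tightness and convergence in
probability of functionals of $\phi|_V$ pass from one regular field to any other.

The area and boundary measures of a field $\phi$ are
$\mu_\phi=\lim_{r\to0}r^{\gamma^2/2}e^{\gamma\phi_r(z)}\dd z$ and
$\nu_\phi=\lim_{r\to0}r^{\gamma^2/4}e^{\gamma\phi_r(x)/2}\dd x$, with semicircle averages in the second case.
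They are invariant under \eqref{coord}, and for $\mu_\phi$ this holds simultaneously for all $\psi$ \cite{SW}.
A quantum surface is a pair $(D,\phi)$ considered modulo \eqref{coord}. We write $\PP_L$ for the law of
the unmarked quantum disk with boundary length $L$ \cite{DMS,AHS1}. One obtains $\PP_L$ from $\PP_1$ by adding
$\frac2\gamma\log L$ to the field, which multiplies areas by $L^2$.

The {\it Dirichlet eigenvalues} $\lambda_1\leq\lambda_2\leq\cdots$ of a simply connected surface $(D,\phi)$ are the
inverses of the nonzero eigenvalues of the operator
\begin{equation}\label{green}
f\mapsto\int_D G_D(\cdot,y)f(y)\,\mu_\phi(\dd y)
\end{equation}
on $L^2(\mu_\phi)$. Here $G_D$ is the Green function of Brownian motion killed on leaving $D$. This operator
does not depend on the coordinates, and we will see that it is Hilbert--Schmidt in all the cases
we consider. We set $H(t):=\sum_ne^{-\lambda_nt}$ and $\zeta(s):=\sum_n\lambda_n^{-s}$.

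\subsection{Brownian loops and their Liouville duration}

Let $P_{z,T}$ be the law of the planar Brownian bridge from $z$ to $z$ with duration $T$. The Brownian loop
measure is
$$\mm:=\int_\C\dd z\int_0^\infty\frac{\dd T}{2\pi T^2}\,P_{z,T}.$$
Modulo rerooting and time change, its restriction to the loops contained in a domain is conformally
invariant \cite{LW}. For $\delta>0$, the loops of diameter at least $\delta$ that stay in a bounded set have
finite mass. So do the loops of diameter at least $\delta$ that stay in the upper half-plane $\HH$ and meet a
given bounded set.

Every loop can be written as $z+\rho\omega$, with the Brownian scaling of time, where $\omega$ is rooted at $0$
and $\max|\omega|=1/2$. In these variables $\mm=\dd z\,\rho^{-3}\dd\rho\,\nn(\dd\omega)$, where
$\nn(\cdot)=\pi^{-1}\E[S^2\mathbf 1\{\mathbf b/S\in\cdot\}]$, the bridge $\mathbf b$ has law $P_{0,1}$, and
$S=2\max|\mathbf b|$. The measure $\nn$ is finite, and the integral of the duration under $\nn$ is $1/\pi$.

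If $\mu$ is a signed measure with a continuous density $f$, set $F_\mu(\omega):=\int f(\omega(u))\,\dd u$. For a
bounded simply connected domain $D$ and $n\geq2$, we have the moment formula \cite{LMR}
\begin{equation}\label{moments}
\int_{\{\omega\subset D\}}F_\mu^n\,\dd\mm=(n-1)!\int G_D(x_1,x_2)\cdots G_D(x_n,x_1)\,\mu(\dd x_1)\cdots\mu(\dd x_n).
\end{equation}
Now let $\mu$ be a positive measure such that $\mu(B(x,r))\leq Cr^\delta$ for some $\delta>0$. Approximate it weakly by
positive measures $\mu_k$ with continuous densities that satisfy such a bound uniformly. Applying \eqref{moments} to
$\mu_k-\mu_j$, we see that $F_{\mu_k}$ converges in every $L^n$, $n\geq2$. The limit $F_\mu$ does not depend on the
approximation. It is therefore conformally invariant, it depends only on $\mu$ near the loop, and it satisfies
\eqref{moments}.

This applies locally to $\mu_\phi$ when $\phi$ is regular, and we call $F_\phi:=F_{\mu_\phi}$ the {\it Liouville
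duration}. Indeed, $\mu_h$ and its circle average approximations all give a ball of radius $r$ a mass whose
$p$-th moment is at most $Cr^{\xi(p)}$, and $\xi(p)>2$. Using these approximations, we recognize the clock
of \cite{Ber1,GRV}:
$$F_h(\omega)=\lim_{r\to0}\int r^{\gamma^2/2}e^{\gamma h_r(\omega(u))}\,\dd u .$$
For almost every bridge, the convergence holds in $L^1(\P)$ \cite{Ber2}. We write $F_h(\omega,B)$ for the part of
this duration that is spent in a set $B$. In particular, $\E[F_h(\omega)]$ is the Euclidean duration of $\omega$ if
$\omega\subset\D$. We also have
\begin{equation}\label{scaling}
F_h(z+\rho\omega)=M_{z,\rho}\,F_{h^{z,\rho}}(\omega),\qquad B(z,\rho)\subset\D.
\end{equation}

For a family $\LL$ of loops, set
$$Z_\LL(s):=\int_\LL F_\phi^s\,\dd\mm,$$
and write $Z_D$ when $\LL$ consists of all loops in $D$. Suppose that $D$ is bounded and simply connected, and that
$\phi$ is regular near $\overline D$. Then \eqref{green} is Hilbert--Schmidt, and the right-hand side of
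\eqref{moments} equals $\int_0^\infty t^{n-1}H(t)\dd t$. The finite measure $tH(t)\dd t$ has an exponential moment, so it is
determined by its moments. Hence the law of $F_\phi$ on $(0,\infty)$, under $\mm$ restricted to the loops in $D$, is
$H(t)\,\dd t/t$. Consequently, whenever $\sigma>0$ and $Z_D(\sigma)<\infty$,
\begin{equation}\label{trace}
Z_D(s)=\int_0^\infty t^{s-1}H(t)\,\dd t=\Gamma(s)\,\zeta(s).
\end{equation}

The next lemma is a version of the usual moment bounds for multiplicative chaos.

\begin{lemma}\label{mom}
For every $q\in(1,p_*)$, there are $C,\beta>0$ such that, for $0<r\leq1$,
$$\int\nn(\dd\omega)\,\E\Big[\sup_{w\in\C}F_h(\omega,B(w,r))^q\Big]\leq Cr^\beta .$$
\end{lemma}

\begin{proof}
Set $v:=q-1$, and choose $\delta>0$ such that $\beta:=v(2-\delta-\gamma^2q/2)>0$. Let $\mathfrak o$ be the occupation
measure of $\omega$, and let $\Lambda$ be the supremum of $\mathfrak o(B(x,u))/u^{2-\delta}$ over all balls. The time
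spent by $\mathbf b$ in a ball of radius $u\leq1/2$ has $n$-th moment $O((u^2\log(1/u))^n)$, and $S$ and $1/S$ have moments
of all orders. A union bound over dyadic squares then shows that $\Lambda$ has moments of all orders under $\nn$.

The two bounds that follow are to be read for the circle average approximation at a scale $r'\ll r$, with $u\geq r'$.
They are uniform in $r'$, and Fatou's lemma lets us pass to the limit. Let $B$ be a ball of radius $2r$. By Girsanov's theorem and the
subadditivity of $x\mapsto x^v$,
$$\E[F_h(\omega,B)^q]\leq C\int_B\mathfrak o(\dd x)\sum_{u=2^{-n}\leq8r}u^{-\gamma^2v}\,\E[F_h(\omega,B(x,u))^v].$$
Taking out the independent factor $e^{\gamma h_{2u}(x)}$ when $u\leq1/4$, and using Jensen's inequality, we get
$$\E[F_h(\omega,B(x,u))^v]\leq Cu^{\gamma^2(v-v^2)/2}(\Lambda u^{2-\delta})^v.$$
Thus $\E[F_h(\omega,B)^q]\leq C\Lambda^v\mathfrak o(B)r^\beta$. It remains to sum over a family of such balls $B$, with bounded
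overlap, chosen so that each ball of radius $r$ lies in one of them.
\end{proof}

The case $r=1$ shows that $m(s):=\int\nn(\dd\omega)\E[F_h(\omega)^s]$ is holomorphic for $0<\sigma<p_*$. We have
$m(1)=1/\pi$ and, by \eqref{scaling},
\begin{equation}\label{first}
\int\nn(\dd\omega)\,\E[F_h(z+\rho\omega)^s]=m(s)\,\rho^{\xi(s)},\qquad B(z,\rho)\subset\D.
\end{equation}

We call a family $\LL$ {\it negligible} if $Z_\LL(1/2)+Z_\LL(2)<\infty$. Then $Z_\LL$ is bounded and holomorphic
on the strip $1/2<\sigma<2$. From now on, SLE means $\mathrm{SLE}_{\gamma^2}$, and $U:=B(0,1/8)$.

\begin{lemma}\label{negl}
Let $\phi$ be regular on $O$, and let $V\Subset O$.
\begin{enumerate}
\item[\rm(i)] Almost surely, for every $\delta>0$, the loops in $V$ of diameter at least $\delta$ form a negligible family.
The same holds for the loops in $V$ that meet a given circle.
\item[\rm(ii)] Suppose that $O\subset\HH$, and let $\LL$ be the family of loops in $V$ that meet an independent chordal
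SLE in $\HH$. Then the variables $\ve Z_\LL(\frac12+\ve)$, $0<\ve\leq\frac12$, are tight.
\end{enumerate}
\end{lemma}

\begin{proof}
After a dilation, we may assume that $V\subset U$ and $\phi=h$. We have $Z_V(2)<\infty$ by \eqref{moments}. Any subfamily of
finite mass is therefore negligible, which gives the first assertion. A loop $z+\rho\omega$ in $V$ has $z\in V$ and
$\rho<1/2$. If $\LL$ consists of the loops in $V$ that meet a closed set $E$ independent of $h$, then \eqref{first} gives
\begin{equation}\label{hit}
\E[Z_\LL(\sigma)]\leq m(\sigma)\int_0^{1/2}\rho^{\xi(\sigma)-3}\,\E\big[|\{z\in V:\mathrm{dist}(z,E)\leq\rho\}|\big]\,\dd\rho .
\end{equation}
For a circle, the area on the right is $O(\rho)$, and the integral converges at $\sigma=1/2$ because $\xi(1/2)>1$. For SLE,
the expected area is $O(\rho^{1-\gamma^2/8})$ by the one-point estimate of \cite{Bef}. By \eqref{xi}, the integral at
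$\sigma=\frac12+\ve$ is then at most $C/\ve$.
\end{proof}

\section{Continuing the zeta function in the bulk}\label{sec:bulk}

Let $Z$ be a function on the strip $1<\sigma<p$. We say that $Z$ is {\it tame with residue $a$} if $(s-1)Z(s)$ has a
holomorphic extension to the strip $1/2<\sigma<p$, which takes the value $a$ at $s=1$ and grows at most polynomially on
every closed substrip. We keep the notation $Z$ for the extension. For $Z=Z_\LL$, tameness includes the
requirement that $Z_\LL(\sigma)<\infty$ for $1<\sigma<p$.

\begin{proposition}\label{bulk}
Let $B$ be a Euclidean ball, and let $\phi$ be regular near $\overline B$. Almost surely, $Z_B$ is tame with residue
$c_\gamma\mu_\phi(B)$. Moreover, $\ve Z_B(\frac12+\ve)\to0$ in probability as $\ve\to0$.
\end{proposition}

We first look at the loops rooted at the origin. Let $\hh$ be the harmonic part of $h|_\D$, and set
$$\Phi(h,s):=\int_{1/2}^1\frac{\dd\rho}{\rho^3}\int\nn(\dd\omega)\,F_h(\rho\omega)^s,\qquad
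\Psi(h,s):=\int_0^1\frac{\dd\rho}{\rho^3}\int\nn(\dd\omega)\,\E[F_h(\rho\omega)^s\mid\hh].$$
By \eqref{first}, the first integral converges for $0<\sigma\leq p$, and the second one for $1<\sigma\leq p$. Let $K$ be the
Lipschitz constant of $\hh$ on $B(0,1/2)$. It has Gaussian tails.

\begin{lemma}\label{cont}
The function $\Psi(h,s)-m(s)/(\xi(s)-2)$ extends holomorphically to the strip $1/2<\sigma<p$, where its modulus is at most
$C|s|e^{CK}$. In particular, the only pole of $\Psi(h,\cdot)$ in this strip is at $s=1$, with residue $c_\gamma$.
\end{lemma}

\begin{proof}
Let $\wt\hh$ be a copy of $\hh$ independent of $h$, with Lipschitz constant $\wt K$, and set $\wt h:=h-\hh+\wt\hh$ in $\D$. Then $\wt h$ is
distributed as $h|_\D$ and is independent of $\hh$. Both harmonic functions vanish at $0$. Hence
$F_h(\rho\omega)=e^XF_{\wt h}(\rho\omega)$ with $|X|\leq\gamma\rho(K+\wt K)$, and
$$|F_h(\rho\omega)^s-F_{\wt h}(\rho\omega)^s|\leq C|s|\,\rho\,e^{C(K+\wt K)}F_{\wt h}(\rho\omega)^\sigma .$$
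Apply \eqref{scaling} to $\wt h$, and note that $\wt h_\rho(0)$ is independent of the pair $(\wt h^{0,\rho},\wt\hh)$.
H\"older's inequality, Lemma \ref{mom} with some $q>p$, and \eqref{first} now give
$$\Big|\int\nn(\dd\omega)\,\E[F_h(\rho\omega)^s\mid\hh]-m(s)\rho^{\xi(s)}\Big|\leq C|s|\,e^{CK}\rho^{1+\xi(\sigma)} .$$
By concavity, $\xi(\sigma)\geq1+\gamma^2/8$ on $[1/2,p]$. The right-hand side is thus integrable against
$\rho^{-3}\dd\rho$ on $(0,1)$, uniformly in $\sigma$. This proves the first assertion. The second one follows from \eqref{xi}, since
$m(1)/\xi'(1)=c_\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bulk}]
We may take $B=U$ and $\phi=h$. Instead of $Z_U$, it is enough to study
$$Z(s):=\int_U\dd z\int_0^{1/2}\frac{\dd\rho}{\rho^3}\int\nn(\dd\omega)\,F_h(z+\rho\omega)^s .$$
Indeed, the additional loops stay in $B(0,1/2)$ and meet $\partial U$, so they are negligible.

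\smallskip
{\it Step 1: a centered expansion.} Set
$$\Delta(h,s):=\Phi(h,s)+4M_{0,1/2}^s\,\Psi(h^{0,1/2},s)-\Psi(h,s).$$
If $\sigma>1$, the middle term is the conditional expectation, given $\ff_{0,1/2}$, of
$\int_0^{1/2}\rho^{-3}\dd\rho\int\nn(\dd\omega)F_h(\rho\omega)^s$. Therefore
\begin{equation}\label{centered}
\E[\Delta(h,s)\mid\hh]=0 .
\end{equation}
By Lemma \ref{cont} and analytic continuation, \eqref{centered} holds for all $s\neq1$ with $1/2<\sigma<p$.
Put $q=q(\sigma):=\min(2,p/\sigma)\in(1,2]$. Lemmas \ref{mom} and \ref{cont} show that
\begin{equation}\label{norm}
\|(s-1)\Delta(h,s)\|_q+\|(s-1)\Psi(h,s)\|_2\leq C(1+|s|)^2 .
\end{equation}
For $k\geq1$ and $z\in U$, set $r_k:=2^{-k}$ and
$$\Delta_k(z):=r_k^{-2}M_{z,r_k}^s\,\Delta(h^{z,r_k},s).$$
Define $\Phi_k(z)$ and $\Psi_k(z)$ in the same way, so that $\Delta_k=\Phi_k+\Psi_{k+1}-\Psi_k$. By \eqref{scaling},
$\Phi_k(z)$ is the contribution to $Z(s)$ of the loops with root $z$ and $\rho\in(r_{k+1},r_k]$. For $V\subset U$, set
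$I_k(V):=\int_V\Delta_k(z)\,\dd z$, and write $I_k:=I_k(U)$. Then
\begin{equation}\label{tele}
\int_U\Psi_1(z)\,\dd z+\sum_{k=1}^{n-1}I_k=\sum_{k=1}^{n-1}\int_U\Phi_k(z)\,\dd z+\int_U\Psi_n(z)\,\dd z .
\end{equation}
For $1<\sigma<p$, the right-hand side converges to $Z(s)$ in $L^1$, since the last term is $O(r_n^{\xi(\sigma)-2})$ in $L^1$.

\smallskip
{\it Step 2: tameness.} When $z$ runs over a translate of the lattice $2r_k\mathbb Z^2$, the balls $B(z,r_k)$ are disjoint.
Given the field outside these balls, the variables $\Delta_k(z)$ are independent, and they are centered by
\eqref{centered}. For independent centered variables and $1\leq q\leq2$, one has $\E|\sum X_i|^q\leq C\sum\E|X_i|^q$ \cite{vBE}.
We apply this bound and average over the translates with Jensen's inequality. The result is
\begin{equation}\label{level}
\E[|I_k(V)|^q]\leq C\,|V|\,r_k^{\xi(q\sigma)-2}\,\E[|\Delta(h,s)|^q].
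\end{equation}
Here $q\sigma=\min(2\sigma,p)$, so that $\xi(q\sigma)-2$ is bounded below by a positive constant on each closed substrip of
$1/2<\sigma<p$. On such a substrip, \eqref{norm} implies that the function
$$(1+|s|)^{-4}\,|s-1|\,\Big(\Big|\int_U\Psi_1(z)\,\dd z\Big|+\sum_{k\geq1}|I_k|\Big)$$
is a.s.\ integrable for the planar Lebesgue measure in $s$. By the mean value property, the left-hand side of \eqref{tele}, multiplied
by $s-1$, converges a.s.\ locally uniformly, and its limit is $O(|s|^4)$ on closed substrips. Hence $Z$ is tame. By Lemma
\ref{cont}, the residue at $s=1$ of the right-hand side of \eqref{tele} is
$$c_\gamma\int_Ur_n^{\gamma^2/2}e^{\gamma h_{r_n}(z)}\,\dd z,$$
and this tends to $c_\gamma\mu_h(U)$.

\smallskip
{\it Step 3: decorrelation of scales.} Let $s=\frac12+\ve\leq p/2$ be real, so that $q=2$. Set $\theta:=\xi(2s)/2-1$, and note that
$\theta\geq c\ve$ by \eqref{xi}. Uniformly in $\ve$, we have
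\begin{equation}\label{L2}
\|\Delta_k(z)\|_2\leq Cr_k^{\theta-1},\qquad\|I_k(V)\|_2\leq C|V|^{1/2}r_k^\theta .
\end{equation}
We claim that, for $j>k$ and $z\in U$,
\begin{equation}\label{decor}
|\E[\Delta_k(z)I_j]|\leq C\,(r_kr_j)^\theta\,2^{-c(j-k)} .
\end{equation}
Recall that $\E[\Delta_j(w)\mid\ff_{w,r_j}]=0$. The points $w$ such that $\overline B(w,r_j)$ avoids $\overline B(z,r_k)$ thus
contribute nothing. Let $V_1$ be the set of all $w\in U$ such that $\overline B(w,r_j)$ meets $\partial B(z,r_k)$ or
$\partial B(z,r_{k+1})$. Then $|V_1|\leq Cr_kr_j$, and \eqref{L2} bounds the contribution of $V_1$ by
$C(r_kr_j)^\theta2^{-(j-k)/2}$.

The remaining points form a set $V_2\subset B(z,r_k)$. For $w\in V_2$, define $\Phi_k^w(z)$ like $\Phi_k(z)$, but without counting
the time spent in $B(w,r_j)$. The variables $\Phi_k^w(z)$, $\Psi_k(z)$ and $\Psi_{k+1}(z)$ are $\ff_{w,r_j}$-measurable, so
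$$\E[\Delta_k(z)\Delta_j(w)]=\E\big[(\Phi_k(z)-\Phi_k^w(z))\,\Delta_j(w)\big].$$
Consider a loop of Liouville duration $F$. Let $F_w$ be the part of it spent in $B(w,r_j)$, and let $F_*:=\sup_wF_w$. Since $s\leq1$,
we have $0\leq F^s-(F-F_w)^s\leq F^{s-1}F_w$. As $\int F_w\,\dd w=\pi r_j^2F$, it follows that
$$\int\big(F^s-(F-F_w)^s\big)^2\,\dd w\leq\pi r_j^2\,F^{2s-1}F_* .$$
For the loop $z+\rho\omega$ with $r_{k+1}<\rho\leq r_k$, we use \eqref{scaling}, H\"older's inequality and Lemma \ref{mom} with exponent $p$ to get
$\int\nn(\dd\omega)\E[F^{2s-1}F_*]\leq Cr_k^{2\theta+2}2^{-c(j-k)}$. These loops have total mass $Cr_k^{-2}$ under
$\rho^{-3}\dd\rho\,\nn(\dd\omega)$. By the Cauchy--Schwarz inequality,
$$\int_{V_2}\E[(\Phi_k(z)-\Phi_k^w(z))^2]\,\dd w\leq C\,r_j^2\,r_k^{2\theta-2}\,2^{-c(j-k)} .$$
On the other hand, $\int_{V_2}\E[\Delta_j(w)^2]\,\dd w\leq Cr_k^2r_j^{2\theta-2}$ by \eqref{L2}. A second use of the
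Cauchy--Schwarz inequality proves \eqref{decor}.

Finally, \eqref{L2} and \eqref{decor} give $\E[(\sum_kI_k)^2]\leq C\sum_kr_k^{2\theta}\leq C/\ve$. Together with \eqref{norm}, this
shows that $\|\ve Z(\frac12+\ve)\|_2\leq C\sqrt\ve$.
\end{proof}

\section{Counting the loops that meet an SLE curve}\label{sec:sle}

An SLE curve drawn on an independent regular field has a {\it quantum length} $\ell$. It is obtained by mapping one side of the
curve conformally to a half-plane and taking the boundary measure. The two sides give the same answer \cite{She}. This length
is finite and has no atoms on compact arcs, is invariant under \eqref{coord}, and depends only on the field near the curve.

Our half-plane model is the $(\gamma-2/\gamma)$-quantum wedge $(\HH,\phi,0,\infty)$, decorated by an independent chordal SLE $\eta$
from $0$ to $\infty$, which we parametrize by quantum length. We use the following properties
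(\cite[Theorem 1.8]{She}, see also \cite{DMS,BP}).
\begin{enumerate}
\item[(a)] Adding a constant to $\phi$ does not change the law of the curve-decorated quantum surface, up to the
parametrization of $\eta$.
\item[(b)] For every $u>0$, the surface $(\HH\setminus\eta[0,u],\phi,\eta(u),\infty)$ decorated by $\eta(u+\cdot)$ has the same law as the original one.
\item[(c)] The coordinates can be chosen so that, on $\HH_1:=\{z\in\HH:|z|>1\}$, the field $\phi$ is the sum of
$(2/\gamma-\gamma)\log|z|$ and of a free-boundary GFF on $\HH$ with zero average on the unit semicircle.
In particular, $\phi$ is regular on $\HH_1$.
\end{enumerate}
For $t>0$ and $0\leq u<v$, set
$$N_t(u,v):=\mm\big(\omega\subset\HH:\ F_\phi(\omega)>t,\ \omega\text{ meets }\eta[0,v]\text{ but not }\eta[0,u]\big),
\qquad b_\gamma:=\frac14\,\E[N_1(0,1)].$$
We also set
\begin{equation}\label{abel}
J_\ve(u,v):=\Big(\frac12+\ve\Big)\int_0^1\sqrt t\,N_t(u,v)\,\ve t^{\ve-1}\,\dd t .
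\end{equation}
By Fubini's theorem, this is $\ve$ times the integral of $(F_\phi\wedge1)^{1/2+\ve}$ over the loops in $\HH$ that meet
$\eta[0,v]$ but not $\eta[0,u]$.

If a field is regular on $O$ and $\alpha\subset O$ is compact, we write $Y_\alpha:=Z_\LL$, where $\LL$ is the family of loops that
meet $\alpha$ and stay in an open set $V$ with $\alpha\subset V\Subset O$. By Lemma \ref{negl}(i), a change of $V$ only
affects a negligible family, and so the choice of $V$ will not matter. If $\alpha\subset\HH_1$, the same lemma and the finiteness
of the mass of large loops show that
\begin{equation}\label{trunc}
Y_\alpha(\sigma)=\int_{\{\omega\subset\HH,\ \omega\cap\alpha\neq\varnothing\}}(F_\phi\wedge1)^\sigma\,\dd\mm+O(1),
\end{equation}
where the $O(1)$ is random but uniform in $\sigma\in[1/2,2]$.

The next lemma is modeled on the half-plane step of \cite[Section 5]{LG}.

\begin{lemma}\label{ergodic}
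We have $0<b_\gamma<\infty$. For $0\leq u<v$, the variables $J_\ve(u,v)$ are integrable, and they converge in $L^1$ to
$2b_\gamma(v-u)$ as $\ve\to0$.
\end{lemma}

\begin{proof}
Adding a constant $a$ to the field multiplies durations by $e^{\gamma a}$ and lengths by $e^{\gamma a/2}$. By (a), (b) and
conformal invariance,
\begin{equation}\label{stretch}
N_t(u,v)\overset{\rm(d)}{=}N_1\big(0,(v-u)/\sqrt t\,\big),
\end{equation}
and the sequence $(N_1(n,n+1))_{n\geq0}$ is stationary. Moreover, $N_t$ is additive over adjacent intervals. By the ergodic theorem for nonnegative
variables, and by monotonicity, $N_1(u,v)/v$ converges a.s.\ as $v\to\infty$. The limit $W\in[0,\infty]$ does not depend on $u$, and
$\E[W]=4b_\gamma$.

Let us check that $W$ is deterministic. For $R>1$, let $\eta^R$ be the part of $\eta$ after its last visit to $\{|z|\leq R\}$. If $u$
is large, $\eta[u,\infty)$ is at distance at least $1$ from the bounded set $\{|z|\leq R\}\cup(\eta\setminus\eta^R)$. The loops
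in $\HH$ that meet both sets have finite mass, and discarding them does not change $W$. Thus $W$ is a function of $\eta^R$ and of
$\phi$ on $\{|z|>R\}$, for every $R$. The tail $\sigma$-field of $(\eta^R)_{R>1}$ is trivial, by the reversibility of SLE \cite{Zh1} and
Blumenthal's law. The tail $\sigma$-field of $\phi$ is also trivial. Indeed, by (c), its angular Fourier modes, as functions of $\log|z|$,
are a drifted Brownian motion and Ornstein--Uhlenbeck processes, all independent. Since $\eta$ and $\phi$ are independent,
$W=4b_\gamma$ a.s. By \eqref{stretch},
\begin{equation}\label{lln}
\sqrt t\,N_t(u,v)\underset{t\to0}{\longrightarrow}4b_\gamma(v-u)\quad\text{in probability.}
\end{equation}

If $b_\gamma$ were zero, \eqref{stretch} would force $F_\phi$ to vanish on almost every loop that meets $\eta$. This is impossible, because
$\phi$ is regular on $\HH_1$ and $\E[F_h(\omega)]>0$. Suppose next that $b_\gamma=\infty$. Truncating the variables in \eqref{lln} at an
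arbitrary level, we see from \eqref{abel} that $J_\ve(u,u+1)\to\infty$ in probability. Choose $u$ and $V\Subset\HH_1$ such that
$\eta[u,u+1]\subset V$ with positive probability. On this event, \eqref{trunc} shows that
$\ve Y_{\eta[u,u+1]}(\frac12+\ve)\to\infty$ in probability, which contradicts Lemma \ref{negl}(ii).

Hence $b_\gamma<\infty$, and the ergodic theorem gives \eqref{lln} in $L^1$. Moreover, $\E[\sqrt tN_t(u,v)]=4b_\gamma(v-u)$ for
every $t$. The last assertion now follows from \eqref{abel}.
\end{proof}

We next remove the special field. Given a sequence $\ve_n\to0$, call a compact arc $\alpha$ of an SLE-type curve {\it good} if
$$Y_\alpha(\sigma)<\infty\ \text{ for all }\sigma\in(\tfrac12,2],\qquad\text{and}\qquad
\ve_nY_\alpha(\tfrac12+\ve_n)\underset{n\to\infty}{\longrightarrow}2b_\gamma\,\ell(\alpha).$$

\begin{lemma}\label{arcs}
Every sequence decreasing to $0$ has a subsequence $(\ve_n)$ with the following property. For any regular field on $\HH$ and an
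independent chordal SLE, almost surely all compact subarcs of the curve contained in $\HH$ are good.
\end{lemma}

\begin{proof}
Consider first the wedge. By Lemma \ref{ergodic}, we can choose the subsequence so that, a.s., $J_{\ve_n}(u,v)\to2b_\gamma(v-u)$
for all rational $u<v$. By monotonicity, this then holds for all $u<v$. Let $\alpha=\eta[u,v]\subset\HH_1$, and let $0<u'<u$. Every
loop counted in $J_\ve(u,v)$ meets $\alpha$. Conversely, a loop in $\HH$ that meets $\alpha$ is counted in $J_\ve(u',v)$ unless it also meets
$\eta[0,u']$, and the latter loops have finite mass. By \eqref{trunc},
$$J_\ve(u,v)-O(\ve)\leq\ve Y_\alpha(\tfrac12+\ve)\leq J_\ve(u',v)+O(\ve).$$
Letting $n\to\infty$ and then $u'\to u$, we find that $\alpha$ is good.

For an open set $V$, the event that all compact subarcs in $V$ are good depends only on the curve and on the field in $V$. By (c), it has
probability one for every regular field if $V\Subset\HH_1$. Any $V\Subset\HH$ is brought to this case by a dilation, which preserves
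the law of SLE.
\end{proof}

We finally move to the Riemann sphere $\widehat\C$. For the rest of the paper, we set
$$\varphi:=h-2Q\log\max(1,|\cdot|)+\mathbf c .$$
This field is regular on $\C$, and it remains so after any M\"obius change of coordinates $\psi$. Indeed, $h$ is M\"obius invariant modulo
constants, and $Q\log|\psi'|-2Q\log\max(1,|\psi|)$ is locally Lipschitz.

Independently of $\varphi$, we pick $(x,y)$ according to a positive density on $\C^2$, and we let $\Upsilon$ be the loop formed by a two-sided
whole-plane SLE through $x$ and $y$. We need three facts from \cite{Zh2}.
\begin{itemize}
\item Given one of the two arcs of $\Upsilon$ between $x$ and $y$, the other one is a chordal SLE in its complement.
\item The law of $\Upsilon$ is equivalent to the SLE loop measure.
\item Given $\Upsilon$, the law of $(x,y)$ is absolutely continuous with respect to the square of the Minkowski content measure
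of $\Upsilon$, which has no atoms.
\end{itemize}

\begin{proposition}\label{loop}
For the field $\varphi$, we have a.s.\ $Y_\Upsilon(\sigma)<\infty$ for all $\sigma\in(\frac12,2]$, and
$\ve Y_\Upsilon(\frac12+\ve)\to2b_\gamma\,\ell(\Upsilon)$ in probability as $\ve\to0$.
\end{proposition}

\begin{proof}
It suffices to prove the almost sure convergence along a subsequence $(\ve_n)$ given by Lemma \ref{arcs}. Condition on one of the two arcs, and map its
complement conformally onto $\HH$. This turns $\varphi$ into a regular field, and the other arc into an independent chordal SLE.
Hence, a.s., all compact arcs of $\Upsilon\setminus\{x,y\}$ are good. Sample a second pair $(x',y')$ from the conditional law of $(x,y)$ given
$\Upsilon$, conditionally independently of everything else. The four points are a.s.\ distinct, and all compact arcs of $\Upsilon\setminus\{x',y'\}$ are good too.

We can therefore cut $\Upsilon$ into finitely many consecutive arcs $\alpha_i$, all of whose subarcs are good. The bound
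$Y_\Upsilon(\sigma)\leq\sum_iY_{\alpha_i}(\sigma)+O(1)$ gives finiteness and the upper limit. For the lower limit, shrink the $\alpha_i$ slightly to disjoint arcs
$\alpha_i'$. The loops that meet two of them are negligible, so $Y_\Upsilon(\sigma)\geq\sum_iY_{\alpha'_i}(\sigma)-O(1)$. The sum of the lengths
$\ell(\alpha_i')$ can be made arbitrarily close to $\ell(\Upsilon)$.
\end{proof}

\section{The perimeter term of the heat trace}\label{sec:main}

Let $D_1$ and $D_2$ be the two components of $\widehat\C\setminus\Upsilon$, in random order. By \cite[Theorem 1.1]{AHS2}, a quantum sphere
decorated by an independent SLE loop is the conformal welding of two quantum disks, which are conditionally independent given their common boundary length.
By \cite[Theorem 1.2]{AHS1}, the uniform embedding of the quantum sphere is the Liouville field, whose law is equivalent to that of $\varphi$.
We use only the following consequence of these two theorems.
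\begin{enumerate}
\item[(W)] The law of the pair of quantum surfaces $((D_1,\varphi),(D_2,\varphi))$ is equivalent to
$\int_0^\infty\PP_L\otimes\PP_L\,\dd L$, and both surfaces have boundary length $\ell(\Upsilon)$.
\end{enumerate}
Each $D_i$ becomes bounded after a M\"obius map that depends only on $\Upsilon$. Hence (W) and scaling show that the operator
\eqref{green} is Hilbert--Schmidt, $\PP_L$-a.s., for every $L>0$.

\begin{theorem}\label{main}
Let $L>0$. Consider a quantum disk with law $\PP_L$, and write $A$ for its area.
\begin{enumerate}
\item[\rm(i)] Almost surely, $\zeta$ extends meromorphically to $\re s>1/2$, with a single pole. This pole is simple, is located at $s=1$, and has residue
$c_\gamma A$. Furthermore, for every $\delta>0$,
$$H(t)=\frac{c_\gamma A}{t}+O(t^{-1/2-\delta}),\qquad t\to0 .$$
\item[\rm(ii)] With the constant $b_\gamma\in(0,\infty)$ of Section \ref{sec:sle}, we have, in probability,
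$$\lim_{\ve\to0}\int_0^1\sqrt t\,\Big(H(t)-\frac{c_\gamma A}{t}\Big)\,\ve t^{\ve-1}\,\dd t
=\lim_{\ve\to0}\sqrt\pi\,\ve\,\zeta\Big(\frac12+\ve\Big)=-b_\gamma L .$$
\end{enumerate}
\end{theorem}

\begin{proof}
{\it Step 1: two disks.} Let $B:=B(0,R)$ and $B':=\widehat\C\setminus\overline B$. We argue on the event $\{\Upsilon\subset B\}$, whose probability tends
to $1$ as $R\to\infty$. Let $\LL$ be the family of loops that meet $\partial B$ and avoid $\Upsilon$, and take $V=B$ in the definition of
$Y_\Upsilon$. Sorting the loops that avoid $\Upsilon$ according to their position relative to $\partial B$, we get
\begin{equation}\label{sort}
Z_{D_1}(s)+Z_{D_2}(s)=Z_B(s)+Z_{B'}(s)+Z_\LL(s)-Y_\Upsilon(s),\qquad1<\sigma<p .
\end{equation}
Proposition \ref{bulk} applies to $B$, and to $B'$ after an inversion. Given $\Upsilon$, send a point enclosed by $\Upsilon$ to infinity
by a M\"obius map. Then $\LL$ becomes a family of loops that stay in a bounded set and meet a circle, so $\LL$ is negligible by Lemma
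\ref{negl}(i). By Proposition \ref{loop}, $Y_\Upsilon$ is holomorphic for $1/2<\sigma<2$ and bounded on closed substrips. In particular, all terms in \eqref{sort} are finite.

The curves $\Upsilon$ and $\partial B$ have zero Lebesgue measure and are independent of $\varphi$, so they carry no quantum area. We conclude that
$Z_{D_1}+Z_{D_2}$ is a.s.\ tame with residue $c_\gamma(\mu_\varphi(D_1)+\mu_\varphi(D_2))$, and that
$$\ve\,(Z_{D_1}+Z_{D_2})(\tfrac12+\ve)\underset{\ve\to0}{\longrightarrow}-2b_\gamma\,\ell(\Upsilon)\quad\text{in probability.}$$

\smallskip
{\it Step 2: one disk.} Take three independent quantum disks with law $\PP_L$. Let $A_i$ be their areas, let $\zeta_i$ be their zeta
functions, and set $Z_i:=\Gamma\zeta_i$. Multiplying lengths by $a$, and thus areas by $a^2$, multiplies $Z_i(s)$ by $a^{2s}$. The conclusions of Step 1 are
invariant under this operation. By (W) and \eqref{trace}, they therefore hold for every fixed $L$. That is, for $i\neq j$, the function $Z_i+Z_j$ is a.s.\ tame with
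residue $c_\gamma(A_i+A_j)$, and $\ve(Z_i+Z_j)(\frac12+\ve)\to-2b_\gamma L$ in probability. In particular, each $Z_i$ is finite for $1<\sigma<p$, and
$$2Z_1=(Z_1+Z_2)+(Z_1+Z_3)-(Z_2+Z_3).$$
Hence $Z:=Z_1$ is a.s.\ tame with residue $c_\gamma A_1$, and $\ve Z(\frac12+\ve)\to-b_\gamma L$ in probability. Since $\Gamma(1)=1$ and
$\Gamma(1/2)=\sqrt\pi$, this proves the assertions about $\zeta$. We now drop the index $1$.

\smallskip
{\it Step 3: the heat trace.} This step is deterministic, and the constants may depend on the disk. Fix
$1/2<\sigma_0<\sigma_1<1<\sigma_2<p$. For $|\tau|\geq2$, consider the rectangle $[\sigma_0,\sigma_2]\times[\tau-1,\tau+1]$.
By tameness, $|Z|\leq C|\tau|^C$ on this rectangle. On its right side, $|Z(s)|\leq|\Gamma(s)|\zeta(\sigma_2)\leq Ce^{-|\tau|}$ by Stirling's formula.
The harmonic measure of that side, seen from $\sigma+i\tau$, is bounded below uniformly in $\sigma\in[\sigma_1,\sigma_2]$. Since $\log|Z|$ is
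subharmonic, we get
$$|Z(\sigma+i\tau)|\leq Ce^{-c|\tau|},\qquad\sigma_1\leq\sigma\leq\sigma_2,\quad|\tau|\geq2 .$$
We may thus move the line of integration in the Mellin inversion formula across the pole:
$$H(t)=\frac1{2\pi i}\int_{\re s=\sigma_2}Z(s)\,t^{-s}\,\dd s=\frac{c_\gamma A}{t}+\frac1{2\pi i}\int_{\re s=\sigma_1}Z(s)\,t^{-s}\,\dd s .$$
The last integral is $O(t^{-\sigma_1})$, and $\sigma_1$ is arbitrarily close to $1/2$. This completes the proof of (i). By (i) and analytic continuation,
$$Z(s)=\frac{c_\gamma A}{s-1}+\int_0^1t^{s-1}\Big(H(t)-\frac{c_\gamma A}{t}\Big)\dd t+\int_1^\infty t^{s-1}H(t)\,\dd t$$
for $\sigma>1/2$. The first and third terms are bounded near $s=1/2$, so (ii) follows from Step 2.
\end{proof}

\begin{corollary}\label{hear}
There is a measurable function of the sequence $(\lambda_n)_{n\geq1}$ which equals $(A,L)$, $\PP_L$-a.s., for every $L>0$. Moreover,
$\PP_L$-a.s., we have $n/\lambda_n\to c_\gamma A$ and
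$$\liminf_{t\to0}\sqrt t\,\Big(H(t)-\frac{c_\gamma A}{t}\Big)\leq-b_\gamma L\leq\limsup_{t\to0}\sqrt t\,\Big(H(t)-\frac{c_\gamma A}{t}\Big).$$
\end{corollary}

\begin{proof}
By Theorem \ref{main}(i), $A=c_\gamma^{-1}\lim_{t\to0}tH(t)$, and Karamata's Tauberian theorem gives $n/\lambda_n\to c_\gamma A$. Choose a
deterministic sequence $\ve_k\to0$ along which the convergence in Theorem \ref{main}(ii) holds $\PP_1$-a.s. Under $\PP_L$, the function
$\zeta(s)$ is multiplied by $L^{2s}$. Hence
$$L=-\frac{\sqrt\pi}{b_\gamma}\lim_{k\to\infty}\ve_k\,\zeta\Big(\frac12+\ve_k\Big),\qquad\PP_L\text{-a.s., for every }L>0 .$$
The averages in Theorem \ref{main}(ii) converge a.s.\ along the same sequence. Since the measures $\ve t^{\ve-1}\dd t$ concentrate at $0$, this gives the two inequalities.
\end{proof}

\rem By \cite[Theorem 1.2]{AHS1}, the quantum surface given by a free-boundary GFF on $\D$ plus an independent Gaussian constant has a law
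equivalent to $\int_0^\infty\PP_L\,\dd L$. The statements of Theorem \ref{main} are unaffected by the addition of a constant to the field. They therefore
also hold for the free-boundary GFF $\phi$ on $\D$, with any normalization, taking $A=\mu_\phi(\D)$ and $L=\nu_\phi(\partial\D)$.

\end{document}
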